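\documentclass[11pt]{article}
\usepackage{amssymb,latexsym,amsmath,amsthm}
\def\R{\mathbb R}
\def\supp{\mathrm{supp}\,}
\def\div{\mathrm{div}\,}
\def\Q{\mathcal Q}
\def\M{\mathcal M}
\def\D{\mathsf D}
\def\eps{\epsilon}
\newcommand{\prf}{\noindent{\bf Proof.\ }}
\newcommand{\prfe}{\hspace*{\fill} $\Box$

\smallskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Stable curvature blow-up in the collapse\\ of a collisionless gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an open set of spherically symmetric, asymptotically flat data
on $\R^3$ for the Einstein-Vlasov system which collapse to a black hole
without a Cauchy horizon. Every observer inside the black hole meets a
curvature singularity in finite time, and the spacetime has no future $C^2$
extension. The data may be arbitrarily dilute and include cold data of
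Oppenheimer-Snyder type. The main step is the nonlinear stability of the
Friedmann singularity at the center. We also show that for this system no
Cauchy horizon with positive area radius emanates from timelike infinity.
\end{abstract}

\section{Introduction}

The standard picture of a black hole goes back to the collapsing dust ball of
Oppenheimer and Snyder \cite{OS}. In the marginally bound version of this
example the interior of the ball carries the metric
\[
g=-dt^2+|dy+H(t)\,y\,dt|^2,\quad H(t)=\frac{2}{3(t_c-t)},\quad y\in\R^3,
\]
and the exterior is a part of the Schwarzschild spacetime. Every observer who
crosses the horizon meets a curvature singularity after a finite time, and the
spacetime cannot be continued. For dust this picture is unstable. If the
density is given a small negative second derivative at the center, then the
central singularity emits light rays and a Cauchy horizon forms,
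cf.~\cite{ES,Chr84,Sm}. We show that the picture becomes stable, within
spherical symmetry, when the particles have a small velocity dispersion.

The matter is then a collisionless gas. Its density $f\geq0$ on the mass
shell of particles with rest mass one is constant along the geodesic flow, and
\[
R_{\mu\nu}-\tfrac12Rg_{\mu\nu}=8\pi T_{\mu\nu},\qquad
T_{\mu\nu}=\int p_\mu p_\nu f\,\frac{dp}{p^0}
\]
in an orthonormal frame. This is the Einstein-Vlasov system. In a spherically
symmetric spacetime we denote by $r$ the area radius and by
$m=\frac r2(1-g(\nabla r,\nabla r))$ the Hawking mass. Initial data on $\R^3$
are called {\em admissible} if they are smooth and spherically symmetric and
have the following properties. The density $f$ has compact support. The radius
$r$ has a negative derivative in the future ingoing null direction. Outside a
compact set the data are induced on a slice of a Schwarzschild exterior of mass
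$M>0$ along which $r\to\infty$ and $|t|/r\to0$. In the development of such data
a sphere is trapped if and only if $2m>r$.

Dafermos and Rendall \cite{DR05,DR16}, using \cite{Daf}, proved that one
trapped sphere suffices for the development to contain a black hole and to
have a complete future null infinity. They also showed that there are two
possible obstructions to strong cosmic censorship, namely a Cauchy horizon
which emanates from the center and one which emanates from timelike infinity.
They excluded the second one if the matter which stays outside the black hole
has sufficiently small mass, cf.~\cite[Theorem~1.5]{DR16}. Untrapped data which
form black holes were constructed in \cite{AKR}. More recently,
Andr\'easson and Rein \cite{AR} proved that Vlasov data close to those of
Oppenheimer and Snyder lead to a trapped sphere, and they left open whether the
curvature of these solutions blows up. To our knowledge, inextendibility has
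not been established for any open set of data on $\R^3$ which form a black hole
in this system.

To state our result we fix, once and for all, a smooth function
$G\colon\R\to[0,\infty[$ which vanishes on $[1,\infty[$ and satisfies
$\int_{\R^3}G(|w|^2)\,dw=1$. A {\em profile} is a radial, non-increasing
function $\mathring\rho\in C^\infty_c(\R^3)$ which equals a constant
$\rho_c>0$ on some ball $|y|\leq\chi_0$. For $\eps>0$ let $\mathcal D_\eps$ be
the data which consist of the Euclidean metric, the density
\begin{equation}\label{data}
\mathring f_\eps(y,p)=\mathring\rho(y)\,\eps^{-3}G(|p|^2/\eps^2),
\end{equation}
and the second fundamental form of a contracting slice, which is determined by
the constraints, cf.~Section~\ref{sec:core}. These data are admissible. If the
amplitude of $\mathring\rho$ is small, then $2m/r$ is small everywhere.

\begin{theorem}\label{thm:main}
There is an integer $k_0$, depending only on $G$, with the following property.
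For every profile, every sufficiently small $\eps>0$, and every $P\geq1$ there
are a ball $B\subset\R^3$ and $\delta>0$ such that the following holds.
Consider admissible data which, over $B$, differ from $\mathcal D_\eps$ by less
than $\delta$ in $C^{k_0}$ and satisfy $|p|\leq P$ on the support of $f$. Let
$(\M,g,f)$ be their maximal globally hyperbolic development.
\begin{itemize}
\item[(a)] $\M$ contains trapped spheres and a black hole, and future null
infinity is complete.
\item[(b)] Every future inextendible causal curve which starts in the interior
of the black hole has finite length, and along it $r\to0$ and
$R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}\to\infty$.
\item[(c)] $(\M,g)$ is future inextendible as a Lorentzian manifold with a
$C^2$ metric.
\item[(d)] The proper time $t$ along the center has a finite supremum $t_*$,
and the energy density at the center satisfies
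$(t_*-t)^2\rho\to3/(32\pi)$ as $t\to t_*$.
\end{itemize}
\end{theorem}

Thus both cosmic censorship conjectures hold, in spherical symmetry, on a
neighborhood of $\mathcal D_\eps$. The perturbed data need not be homogeneous
anywhere, and outside $B$ they are only required to be admissible. The number
$\delta$ depends on $\eps$, as the example of dust suggests it must. We do not
determine the asymptotics of the singularity away from the center, and we do
not exclude that it contains null segments on which $r=0$.

The constant in (d) is that of a Friedmann universe filled with radiation.
Stability of Friedmann singularities is known without symmetry in the presence
of a scalar field or a stiff fluid \cite{RoSp}, also if Vlasov matter is added
to the scalar field \cite{FU}. In those results the stiff matter dominates near
the singularity. Friedmann-like singularities which are driven by massless
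Vlasov matter have been constructed from data at the singularity \cite{Ang}.
They are linearly unstable: anisotropic perturbations oscillate and grow like
$a^{-1/2}$ as the scale factor $a$ tends to zero, cf.~\cite{RS}. Our proof rests
on the observation that this instability does not reach the center. Spherical
symmetry forces the anisotropy to vanish there, and the comoving radius of the
past light cone of the central singular point shrinks like $a$, which is faster
than the perturbations grow.

The proof has three steps. First we show that the solution launched by
$\mathcal D_\eps$ has an exactly homogeneous core which survives up to the
singularity. The uniqueness argument for this, in a region which particles can
leave but not enter, is due to Rein and Taegert \cite{RT} in the Newtonian case
and was carried over to general relativity in \cite{AR}. Next we prove that
the central singularity of the core is stable. As a consequence trapped spheres
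accumulate at it, which excludes the first kind of Cauchy horizon. Finally we
exclude the second kind for all admissible data which form a trapped sphere,
without a smallness condition. These steps are Theorems~\ref{thm:core},
\ref{thm:stab}, and~\ref{thm:bh} below.

\section{Solutions with a Friedmann core}\label{sec:core}

We use the following standard facts about the Cauchy problem,
cf.~\cite{CB,Ri}. Smooth data have a local development and a maximal one. Every
globally hyperbolic development of an open piece of an acausal spacelike
hypersurface of the maximal development embeds into the latter. Cauchy
stability holds in the following form. Let $\mathcal K$ be a compact set in the
future of the initial slice whose causal past meets this slice in the interior
of a ball $B$. Then data which are $C^{l+l_0}$ close to the given ones over $B$
and have uniformly bounded momenta there launch solutions which are $C^l$ close
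to the given one on $\mathcal K$ and have uniformly bounded momenta there;
$l_0$ is an absolute constant. The identifications can be made by wave maps and
then respect spherical symmetry.

On the two-dimensional quotient of a spherically symmetric solution, with
indices $a,b,\ldots$, the Einstein equations imply that
\begin{equation}\label{hess}
\nabla_a\nabla_br=\frac m{r^2}g_{ab}-4\pi r\,(T_{ab}-g_{ab}\,g^{cd}T_{cd}).
\end{equation}
The function $m/r^3$ extends smoothly to the center. Near the center we shall
write the metric as
\begin{equation}\label{flat}
g=-N^2dt^2+|dy+b\,dt|^2,\quad b=Nh\,y,\quad N(t,0)=1,
\end{equation}
where $y\in\R^3$, $r=|y|$, and $N,h>0$ are smooth radial functions. Then
$2m=h^2r^3$, so a sphere is trapped if and only if $hr>1$. A smooth solution of
the Einstein-Vlasov system in this form, with compact support in $p$, is called
{\em flatly sliced}.

\begin{lemma}\label{lem:slices}
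Consider a spherically symmetric region in which $h:=(2m/r^3)^{1/2}>0$ and $r$
has a negative derivative in the future ingoing null direction. There is a
unique smooth, future directed, radial unit vector field $\nu$ such that
$\nu r=-hr$ and $er=1$, where $e\perp\nu$ is the outward radial unit vector.
It depends continuously on $g$, with a fixed loss of derivatives. The
hypersurfaces orthogonal to $\nu$ which meet the center are the slices of a
representation \eqref{flat}.
\end{lemma}

\prf
Off the center the condition $(\nu-e)r=-(1+hr)$ fixes the ingoing null vector
$\nu-e$ and hence the frame. The definition of $m$ then gives
$(\nu+e)r=1-hr$. Near the center let $(\tilde\nu,\tilde e)$ be the frame of
any smooth symmetric slicing. The two frames differ by a boost with rapidity
\[
\zeta=\ln\frac{\tilde er-\tilde\nu r}{1+hr}.
\]
When continued to negative radial distances, $r$ and $\tilde\nu r$ are odd
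while $h$ and $\tilde er$ are even. Since
$(\tilde er)^2-(\tilde\nu r)^2=1-h^2r^2$, the function $\zeta$ is smooth and
odd. Hence $\nu$ is smooth, and the formula shows its continuous dependence on
$g$. By symmetry $\nu$ is hypersurface orthogonal, and the hypersurfaces are
flat because $er=1$. We label them by proper time at the center.
\prfe

For \eqref{flat} the geodesics have the Hamiltonian $Np^0-b\cdot p$ with
$p^0=\sqrt{1+|p|^2}$. Since the matrix $\nabla b$ is symmetric, the Vlasov
equation reads
\begin{equation}\label{vlasov}
\partial_tf+\Big(N\frac p{p^0}-b\Big)\cdot\nabla_yf
+\big((\nabla b)p-p^0\nabla N\big)\cdot\nabla_pf=0.
\end{equation}
Let $\rho=\int p^0f\,dp$ and $j=\int pf\,dp$. From \eqref{hess} we get
$\partial_rm=4\pi r^2(\rho-h\,y\cdot j)$, and the $(\nu,e)$ component of
\eqref{hess} determines $\nabla N$. Hence
\begin{equation}\label{fields}
h^2(y)=8\pi\int_0^1\tau^2(\rho-h\,y\cdot j)\big|_{\tau y}\,d\tau,\qquad
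\nabla N=\frac{4\pi Nj}{h},
\end{equation}
and as a consequence
\begin{equation}\label{divb}
\div b=N\Big(\frac{4\pi\rho}h+\frac{3h}2\Big).
\end{equation}
Conversely, if \eqref{fields} holds on one slice, then the Euclidean metric,
the second fundamental form $-\nabla b/N$, and $f$ satisfy the constraints.
For \eqref{data} we have $j=0$, and the positive root $h$ of \eqref{fields}
defines $\mathcal D_\eps$.

The homogeneous solution which agrees with $\mathcal D_\eps$ on
$|y|\leq\chi_0$ is the flat Friedmann solution
\begin{equation}\label{hom}
f=\rho_c\,\eps^{-3}G(a^2|p|^2/\eps^2),\quad N=1,\quad
h=H=-\frac{\dot a}a,\quad 3H^2=8\pi\rho,
\end{equation}
with $a(0)=1$. Let $H_0^2=8\pi\rho_c/3$ and $t_c=2/(3H_0)$. Since
$\rho\geq\rho_ca^{-3}$, we have $H\geq H_0a^{-3/2}$. Therefore
$a(t)\leq a_0(t):=(1-t/t_c)^{2/3}$, the function $a$ tends to zero at some time
$t_\eps\leq t_c$, and
\begin{equation}\label{horizon}
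\frac1{aH}\leq\frac{\sqrt a}{H_0},\qquad
\int_t^{t_\eps}\frac{dt'}{a(t')}\leq\frac{2\sqrt{a(t)}}{H_0}.
\end{equation}

\begin{theorem}\label{thm:core}
For sufficiently small $\eps$ the maximal development of $\mathcal D_\eps$
contains the region $\{0\leq t<t_\eps,\ |y|<a(t)\chi_0/4\}$ of the Friedmann
solution \eqref{hom}.
\end{theorem}

For a general flatly sliced solution we write $H(t):=h(t,0)$. With
$\langle q\rangle=\sqrt{1+|q|^2}$ we define
\[
\|\phi\|_{n,\alpha}:=\sum_{k+l\leq n}\ \sup_{|x|\leq2,\ q\in\R^3}
\langle q\rangle^5(\alpha^2+|q|^2)^{l/2}\,|\nabla_x^k\nabla_q^l\phi(x,q)|.
\]
The next theorem is the main step.

\begin{theorem}\label{thm:stab}
There are $n\in\mathbb N$ and $\delta_0>0$, depending only on $G$, with the
following property. Let a flatly sliced solution be given near the ball
$\{t=t_0,\ |y|\leq2/H(t_0)\}$, and let $h\geq\frac34H$ on this ball. Assume that
for some $A>0$ and $0<\alpha_0\leq\delta_0$,
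\[
\big\|A^{-1}f\big(t_0,x/H(t_0),q/\alpha_0\big)-G(|q|^2)\big\|_{n,\alpha_0}
\leq\delta_0 .
\]
Then there is $t_*<\infty$ such that the data on the ball launch a flatly
sliced solution on $W=\{t_0\leq t<t_*,\ |y|\leq2/H(t)\}$, and the following
holds.
\begin{itemize}
\item[(a)] $H$ is increasing, $(t_*-t)H(t)\to1/2$, and $h\geq\frac34H-\frac1{20}H$
on $W$. In particular the spheres with $Hr=3/2$ are trapped.
\item[(b)] Along future directed causal curves $Hr$ is strictly increasing
where $Hr\geq3/2$, and every outgoing light ray from the center reaches
$Hr=3/2$.
\item[(c)] Let $\alpha(t)=\alpha_0\exp(-\int_{t_0}^tH)$. As $t\to t_*$ we have
$N\to1$, $h/H\to1$, and $f(t,x/H,q/\alpha)\to F_\infty(|q|)$ for some function
$F_\infty$, uniformly and at the rate $\alpha^{1/3}$.
\end{itemize}
\end{theorem}

For the third theorem we recall the global structure of the development of
admissible data, cf.~\cite{Daf,DR05,DR16}. To the future of the initial slice,
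\[
g=-\Omega^2du\,dv+r^2d\omega^2 ,
\]
where $(u,v)$ ranges over a relatively open subset $\Q$ of $\{|u|\leq v<1\}$
which contains the causal past, within this set, of each of its points. The
initial slice is $\{u+v=0\}$, and the center is $\{0\leq u=v<v_*\}$ for some
$v_*\leq1$. In particular, $u<v_*$ on $\Q$. By \eqref{hess},
\begin{equation}\label{ray}
\partial_u(\Omega^{-2}\partial_ur)\leq0,\qquad
\partial_v(\Omega^{-2}\partial_vr)\leq0 ,
\end{equation}
so $\partial_ur<0$ on $\Q$. The {\em outgoing rays} are the non-empty sets
$\Q\cap\{u=\mathrm{const}\}$. Let $u_H$ be the supremum of those $u$ for which
$r$ is unbounded on the outgoing ray. Suppose that $\Q$ contains a trapped
sphere. Then by \cite[Theorem~1.5]{DR16} future null infinity is complete, and
$r\leq2M$ on the event horizon $u=u_H$. The interior of the black hole is
$\{u>u_H\}$.

\begin{theorem}\label{thm:bh}
Suppose that the development of admissible data contains a trapped sphere.
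\begin{itemize}
\item[(a)] The event horizon extends to $v=1$, and $r\to0$ at the future end of
every outgoing ray with $u>u_H$.
\item[(b)] Suppose in addition that $v_*<1$ and that
\begin{equation}\label{covered}
\sup_{\Q\cap\{u\geq u'\}}r\to0,\qquad
\inf_{\Q\cap\{u\geq u'\}}\frac m{r^3}\to\infty\qquad\mbox{as }u'\to v_* .
\end{equation}
Then assertions (b) and (c) of Theorem~\ref{thm:main} hold.
\end{itemize}
\end{theorem}

Part (a) says that no Cauchy horizon with $r>0$ emanates from timelike
infinity. Before proving the three theorems we deduce the main result.

\smallskip

\noindent{\bf Proof of Theorem~\ref{thm:main}.}
Fix $\eps$ as in Theorem~\ref{thm:core}. By \eqref{horizon} we can choose $t_0$
so close to $t_\eps$ that $\alpha_0:=a(t_0)/\eps\leq\delta_0$ and the ball
$\{t=t_0,\ |y|\leq3/H(t_0)\}$ lies in the Friedmann region. With
$A=\rho_c\eps^{-3}$, the norm in Theorem~\ref{thm:stab} vanishes for the
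unperturbed solution. We apply Cauchy stability to a compact neighborhood of
this ball, which determines $B$, and then Lemma~\ref{lem:slices}. If $k_0-n$
exceeds an absolute constant and $\delta$ is small, the perturbed development
contains a flat slice which satisfies the assumptions of
Theorem~\ref{thm:stab}. By part (b) of that theorem the region $W$ without its
lateral boundary is a globally hyperbolic future development of the open ball,
so it embeds into $\M$.

This gives (a). It also gives (d), since $8\pi\rho=3H^2$ at the center and the
center cannot be continued past $t_*$, where the density blows up. A past
directed radial light ray from a central point of $W$ remains in
$\{Hr<3/2\}$ until it reaches $t=t_0$. Hence $v$ is bounded along the center by
its value at a point of $\Q$, and $v_*<1$.

Consider the outgoing ray which leaves the center at a time $t\geq t_0$. Until
it reaches $Hr=3/2$ we have $r\leq3/(2H(t))$ and $2m/r^3=h^2\geq H(t)^2/4$.
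From then on it is trapped by \eqref{ray}, so $r$ decreases and
$2m/r^3\geq r^{-2}\geq4H(t)^2/9$. Since $H(t)\to\infty$, this proves
\eqref{covered}, and Theorem~\ref{thm:bh} yields (b) and (c).
\prfe

\section{Proof of Theorem~\ref{thm:core}}

\subsection{Estimates for the metric}

Tensors are measured in the Euclidean norm over all ordered indices, and
$\|\cdot\|$ is the supremum norm on a ball centered at the origin. It will be
essential in Section~\ref{sec:stab} that the constant in the first lemma does
not depend on $k$.

\begin{lemma}\label{lem:radial}
Let $c=w\,y$ with a smooth radial function $w$. Then
\[
\|\nabla^{k+1}c\|\leq5\,\|\nabla^k\div c\|,\quad k\geq0 .
\]
\end{lemma}

\prf
Let $\theta=\div c=3w+y\cdot\nabla w$. Then
$w(y)=\int_0^1\tau^2\theta(\tau y)\,d\tau$, and so
$(k+3)\|\nabla^kw\|\leq\|\nabla^k\theta\|$. The identity
$y\cdot\nabla\nabla^kw=\nabla^k\theta-(k+3)\nabla^kw$ bounds $r$ times the
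radial derivative of $\nabla^kw$ by $2\|\nabla^k\theta\|$. The tensor field
$\nabla^kw$ is equivariant under rotations. Hence $r$ times its derivative in a
tangential unit direction is the action of an infinitesimal rotation on its
$k$ indices, and is bounded by $k|\nabla^kw|\leq\|\nabla^k\theta\|$. Thus
$r|\nabla^{k+1}w|\leq\sqrt6\,\|\nabla^k\theta\|$. The remaining $k+1$ terms in
$\nabla^{k+1}c$ have norm $\sqrt3\,|\nabla^kw|$ each, and
$\sqrt6+\sqrt3<5$.
\prfe

\begin{lemma}\label{lem:fields}
Let $k\geq0$ and $\Lambda\geq1$. Consider smooth solutions of \eqref{fields}
with $N(0)=1$ on a ball of radius at most $\Lambda$ such that $h\geq1/\Lambda$
and $\|(\rho,j)\|_{C^k}\leq\Lambda$. Let $\mathcal F=(h,N,\nabla N,b,\nabla b)$.
Then, with $C=C(k,\Lambda)$,
\[
\|\mathcal F\|_{C^k}\leq C,\qquad
\|\mathcal F\|_{C^{k+1}}\leq C\big(1+\|(\rho,j)\|_{C^{k+1}}\big),
\]
and any two such solutions satisfy
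$\|\mathcal F-\tilde{\mathcal F}\|_{C^k}\leq
C\|(\rho-\tilde\rho,j-\tilde\jmath)\|_{C^k}$.
\end{lemma}

\prf
By \eqref{fields}, $\|h\|^2\leq C(1+\|h\|)$. If we differentiate the equation
for $h^2$ $i$ times and use $|y\cdot j|\leq Cr$, we find that
\[
|\nabla^ih|(r)\leq S_i+C\int_0^r|\nabla^ih|(r')\,dr' .
\]
Here $S_i$ involves derivatives of $h$ of order less than $i$ and derivatives
of $(\rho,j)$ of order at most $i$, and it is linear in those of order $i$.
Gronwall's lemma and induction give the two bounds for $h$. The difference
$h-\tilde h$ satisfies inequalities of the same form for $0\leq i\leq k$, in
which every term of $S_i$ contains a difference as a factor. The assertions for
$N$ and $\nabla N$ follow from the second equation in \eqref{fields}, and those
for $b$ and $\nabla b$ from \eqref{divb} and Lemma~\ref{lem:radial}.
\prfe

\begin{lemma}\label{lem:cont}
Let a flatly sliced solution be given on $\{t_0\leq t<t_1,\ |y|\leq R(t)\}$
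with $t_1<\infty$. Assume that $1/h$, the support of $f$, and
$f,\nabla_yf,\nabla_pf$ are bounded. Assume further that either
\begin{itemize}
\item[(i)] $R$ is constant and $f=0$ for $|y|\geq R-1$, or
\item[(ii)] $R=2/H$, and $\dot R+N(1+hR)\leq-1/2$ on the lateral boundary.
\end{itemize}
Then the solution extends beyond $t_1$ as a flatly sliced solution on
$\{|y|\leq R(t)\}$.
\end{lemma}

\prf
In both cases no particles enter through the lateral boundary. Suppose that $f$
is bounded in $C^k$ with respect to $(y,p)$, where $k\geq1$. By
Lemma~\ref{lem:fields} the derivatives of order $k+1$ satisfy transport
equations with right hand sides bounded by $C(1+\|f(t)\|_{C^{k+1}})$. By
induction all derivatives with respect to $(y,p)$ are bounded. The time
derivatives are then determined and bounded successively by \eqref{vlasov} and
by the time derivatives of \eqref{fields}, which are Volterra equations as in
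the previous proof. So the solution is smooth up to $t=t_1$.

We extend $f(t_1)$ smoothly and symmetrically to a slightly larger ball and
solve \eqref{fields} there as ordinary differential equations in $r$. The
resulting data have a local development; the sign of the extension of $f$ plays
no role for this. Lemma~\ref{lem:slices} puts the development into the form
\eqref{flat}, with the given slice as $\{t=t_1\}$. The two pieces join
smoothly, because all their derivatives at $t=t_1$ are determined by $f(t_1)$.
Since no particles enter, $f$ remains non-negative for $|y|\leq R(t)$.
\prfe

\subsection{The cold limit}

We fix $0<T<t_c$ such that
\begin{equation}\label{Tdef}
2\sqrt{a_0(T)}/H_0\leq\chi_0/4 .
\end{equation}
In this section constants depend on $T$ and $\mathring\rho$, but not on
$\eps$. Let $\phi(t,y,w)=\eps^3f(t,y,\eps w)$, $w^0=\sqrt{1+\eps^2|w|^2}$, and
$\hat\jmath=\int w\phi\,dw$. Then $\rho=\int w^0\phi\,dw$ and
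$j=\eps\hat\jmath$, and \eqref{vlasov} becomes
$\partial_t\phi+X\cdot\nabla_{y,w}\phi=0$ with
\[
X=\Big(\eps N\frac w{w^0}-b,\ \ (\nabla b)w-\frac{4\pi w^0N\hat\jmath}h\Big).
\]
This system is regular at $\eps=0$, where it can be solved explicitly. Let
$\mathring h(z)^2=8\pi\int_0^1\tau^2\mathring\rho(\tau z)\,d\tau$. This
function is non-increasing in $|z|$ and equals $H_0^2$ for $|z|\leq\chi_0$.
Hence
\[
Y(t,z)=\big(1-\tfrac32\mathring h(z)t\big)^{2/3}z
\]
is a diffeomorphism of $\R^3$ for $0\leq t\leq T$. The solution is $N_0=1$ and
\[
h_0(t,Y)=\frac{\mathring h(z)}{1-\frac32\mathring h(z)t},\qquad
\phi_0(t,Y,w)=\mathring\rho(z)\,G\big(|(\partial_zY)^{\sf T}w|^2\big).
\]
Indeed, $\phi_0$ is transported by $X_0=(-b_0,(\nabla b_0)w)$ and is even in
$w$, and $h_0^2|Y|^3=\mathring h^2|z|^3$ is twice the conserved mass inside the
shell $z$. For $|y|\leq a_0(t)\chi_0$ we have $h_0=-\dot a_0/a_0$.

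Let $\phi_0$ be supported in $\{|y|\leq R_0,\ |w|\leq w_0\}$ for $t\leq T$. We
work on the ball $|y|\leq R_0+2$. By the second part of the proof of
Lemma~\ref{lem:cont}, $\mathcal D_\eps$ launches a flatly sliced solution for a
short time. Suppose that on some subinterval $[0,t_1[$ of $[0,T]$,
\[
\supp\phi\subset\{|y|\leq R_0+1,\ |w|\leq w_0+1\},\quad
\|\phi-\phi_0\|_{C^1}\leq1,\quad h\geq\tfrac12\min h_0 .
\]
By Lemma~\ref{lem:fields}, the $C^1$ norms of $h-h_0$ and, for bounded $w$, of
$X-X_0$ are at most $C(\eps+\|\phi-\phi_0\|_{C^1})$. We apply Gronwall's lemma
to
\[
(\partial_t+X\cdot\nabla)(\phi-\phi_0)=(X_0-X)\cdot\nabla\phi_0
\]
and to its first derivatives, and obtain $\|\phi-\phi_0\|_{C^1}\leq C\eps$. The
characteristics of $X$ and $X_0$ which start in the initial support therefore
differ by $O(\eps)$. For small $\eps$ this improves all three assumptions. By
Lemma~\ref{lem:cont} the solution exists on $[0,T]$, and
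\begin{equation}\label{coldest}
N=1+O(\eps),\qquad h=h_0+O(\eps).
\end{equation}
Outside the matter it is a Schwarzschild solution by Birkhoff's theorem, and it
extends as such to $[0,T]\times\R^3$. Since $N$ and $b$ are bounded, this slab
belongs to the maximal development.

\subsection{The homogeneous core}

Let $\phi_h$ and $X_h$ be the rescaled density and the vector field of the
Friedmann solution \eqref{hom}. On $[0,T]$ its scale factor $a$ and its
function $H$ differ from $a_0$ and $-\dot a_0/a_0$ by $O(\eps^2)$. We define
\[
R(t):=a(t)\chi_0\Big(1-\frac t{2T}\Big)\leq a_0(t)\chi_0,\qquad
\mbox{so that}\quad\dot R=-HR-\frac{a\chi_0}{2T}.
\]
Backward characteristics of $X$ which start with $|w|\leq w_0+1$ remain in a
fixed bounded range of $w$. By \eqref{coldest} their radial velocity at
$|y|=R(t)$ is $-HR+O(\eps)$, which exceeds $\dot R$ for small $\eps$. Hence
they remain in the core $|y|\leq R(t)$ if they start there.

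Let $d(t)$ be the supremum of $|\phi-\phi_h|$ over the core at time $t$.
Lemma~\ref{lem:fields} with $k=0$, applied on the ball of radius $R(t)$, gives
$|X-X_h|\leq Cd(t)$ there. We integrate
$(\partial_t+X\cdot\nabla)(\phi-\phi_h)=(X_h-X)\cdot\nabla\phi_h$ along the
characteristics and find that $d(t)\leq C\int_0^td$. Thus $d=0$, and the two
solutions coincide in the core.

At time $T$ the core has comoving radius $\chi_0/2$. By \eqref{horizon} and
\eqref{Tdef}, its domain of dependence in the Friedmann spacetime contains
$\{T\leq t<t_\eps,\ |y|<a(t)\chi_0/4\}$. This region therefore belongs to the
maximal development.
\prfe

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

\subsection{Self-similar variables}

We introduce
\[
s=\int_{t_0}^tH,\quad\alpha=\alpha_0e^{-s},\quad x=Hy,\quad q=\alpha p,\quad
f=A\,\phi(s,x,q),
\]
and $q^0=\sqrt{\alpha^2+|q|^2}$, $\hat q=q/q^0$. The region $W$ becomes
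$|x|\leq2$. Since $H$ is taken from the solution itself, the unknown time of
the singularity does not enter. A prime denotes $d/ds$, and $\nabla$ now means
$\nabla_x$. Let
\[
\sigma(s)=\int q^0\phi(s,0,q)\,dq,\qquad
(\varrho,J,\Pi,\Theta)=\frac1\sigma\int q^0
\big(1,\hat q,\hat q^{\otimes2},\hat q^{\otimes3}\big)\phi\,dq .
\]
Then $\varrho=1$ and $J=0$ at $x=0$. From $3H^2=8\pi A\alpha^{-4}\sigma$ we get
\begin{equation}\label{Hprime}
H'/H=2+\sigma'/(2\sigma).
\end{equation}
Let $\lambda=h/H$ and $c=b-x=(N\lambda-1)x$. The equations \eqref{fields} hold
in the variable $x$ with $(h,8\pi\rho,8\pi j)$ replaced by
$(\lambda,3\varrho,3J)$. In particular,
\begin{equation}\label{ssfields}
\nabla N=\frac{3NJ}{2\lambda},\qquad
\div c=\frac{3N}2\Big(\frac\varrho\lambda+\lambda\Big)-3 .
\end{equation}
The Vlasov equation becomes
\begin{equation}\label{ssvlasov}
\mathcal T\phi:=\partial_s\phi+(x+\hat q+X)\cdot\nabla\phi
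+V\cdot\nabla_q\phi=0,
\end{equation}
where
\[
X=\frac{\sigma'}{2\sigma}x-c+(N-1)\hat q,\qquad V=(\nabla c)q-q^0\nabla N .
\]
Both $X$ and $V$ vanish at $x=0$, and so
\begin{equation}\label{sigma}
\sigma'=-\int\Big(\frac{\alpha^2}{q^0}\phi+q\cdot\nabla\phi\Big)(s,0,q)\,dq .
\end{equation}

For an integer $n\geq3$, which is fixed below, we define
\[
E_{k,l}(s)=\sup_{|x|\leq2,\ q}\langle q\rangle^5(q^0)^l
|\nabla^k\nabla_q^l\phi|,\qquad E=\sum_{k\geq1,\ k+l\leq n}E_{k,l}.
\]
Thus $E$ measures the inhomogeneity of the solution. Let
$\Lambda_l=\sup\langle q\rangle^{5+l}|\nabla^l_qG(|q|^2)|$ and
$\sigma_0=\int|q|G(|q|^2)\,dq$. We consider an interval $[0,s_1[$ on which the
solution exists and
\begin{equation}\label{boot}
E\leq\eta:=\delta_0^{1/2}e^{-s/3},\quad
E_{0,l}\leq\Lambda_l+1\ \ (l\leq n),\quad
\sigma\geq\frac{\sigma_0}2,\quad\lambda\geq\frac12 .
\end{equation}
For small $\delta_0$ these inequalities are strict at $s=0$, and
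$\alpha\leq\eta$.

Constants $K$ depend only on $G$, and {\em not} on $n$, whereas constants $C$
may depend on $G$ and $n$. We write $O_k(\kappa)$ for a function of $x$ with
$C^k$ norm at most $C\kappa$. For $1\leq k\leq n$ we have
\begin{equation}\label{moments}
\|\nabla^k(\varrho,J,\Pi,\Theta)\|\leq KE_{k,0}.
\end{equation}
We compare with the solution $\varrho=\lambda=N=1$, $J=0$ of the field
equations. Lemma~\ref{lem:fields} and \eqref{sigma} give
\begin{equation}\label{small}
\lambda-1=O_n(E),\quad N-1=O_{n+1}(E),\quad c=O_{n+1}(E),\quad
|\sigma'|\leq C\eta .
\end{equation}
In the second equation of \eqref{ssfields} the terms linear in $\lambda-1$
cancel. Hence
\begin{equation}\label{linfields}
\nabla N=\tfrac32J+O_n(E^2),\qquad
\nabla\div c=\tfrac92J+\tfrac32\nabla\varrho+O_{n-1}(E^2).
\end{equation}
Let $d_k=\|\nabla^{k+1}N\|+\|\nabla^{k+1}c\|$. By Lemma~\ref{lem:radial},
\begin{equation}\label{dk}
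d_k\leq K\big(\|\nabla^kJ\|+\|\nabla^{k-1}J\|+\|\nabla^k\varrho\|\big)+CE^2,
\quad1\leq k\leq n.
\end{equation}

A future directed causal curve satisfies $dx/ds=x+\xi+O(\eta)$ with
$|\xi|\leq1$, and $\xi=x/|x|$ for an outgoing radial light ray. For small
$\delta_0$ backward characteristics therefore remain in $|x|\leq2$. Moreover,
condition (ii) of Lemma~\ref{lem:cont} holds, since
$\dot R+N(1+hR)=-4+3+O(\eta)$.

\subsection{Derivatives of the particle density}

The term $x\cdot\nabla$ in \eqref{ssvlasov} damps derivatives of order $k$ at
the rate $k$. Damping of high derivatives by the rescaling is familiar from
self-similar blow-up, cf.~\cite{MRRS}. Derivatives of supremum norms are
understood as upper right derivatives.

\begin{lemma}\label{lem:transport}
Under the assumptions \eqref{boot}, $E_{0,l}'\leq C\eta$ for $l\leq n$. For
$k,l\geq1$,
\begin{align}
E_{k,0}'&\leq-kE_{k,0}+Kd_k+C\eta E,&&k\leq n,\label{Ek}\\
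E_{k,l}'&\leq-kE_{k,l}+Cd_k+C\sum_{i<l}E_{k+1,i}+C\eta E,&&k+l\leq n.
\label{Ekl}
\end{align}
\end{lemma}

\prf
For $i,i'\leq n$ we have $|\nabla_q^i\hat q|\leq C(q^0)^{-i}$ and, by
\eqref{small},
\[
|\nabla^{i'}\nabla_q^iX|\leq C\eta\,(q^0)^{-i},\qquad
|\nabla^{i'}\nabla_q^iV|\leq Cd_{i'}(q^0)^{1-i},\qquad d_{i'}\leq CE .
\]
Since $\partial_sq^0\leq0$, the weight
$\omega=\langle q\rangle^5(q^0)^l$ satisfies $\mathcal T\omega\leq CE\omega$.
We apply $\nabla^k\nabla_q^l$ to \eqref{ssvlasov}, multiply by $\omega$, and
estimate the commutators.

The commutator with $x\cdot\nabla$ gives the damping $-kE_{k,l}$. The one with
$\hat q\cdot\nabla$ is bounded by $C\sum_{i<l}E_{k+1,i}$, and it is absent for
$l=0$. Each term of the commutator with $X\cdot\nabla$ contains an
$x$-derivative of $\phi$ and at most $n$ derivatives of $\phi$ in total, so it
is bounded by $C\eta E$. In the commutator with $V\cdot\nabla_q$ the terms
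which contain an $x$-derivative of $\phi$ are bounded by $CE^2$. In the other
terms all $k$ derivatives with respect to $x$ fall on $V$, and they are bounded
by $Cd_k$. For $l=0$ and $k\geq1$ the only such term is
$\nabla^kV\cdot\nabla_q\phi$, which is bounded by $d_kE_{0,1}\leq Kd_k$.
Integration along the characteristics gives \eqref{Ek} and \eqref{Ekl}. For
$k=0$ all the terms are bounded by $C\eta$.
\prfe

\subsection{The moment equations}

The damping in \eqref{Ek} dominates the term $Kd_k$ only for large $k$. For
small $k$ we need the structure of the equations. Let
$\D=\partial_s+x\cdot\nabla$.

\begin{lemma}\label{lem:moments}
Under the assumptions \eqref{boot} the triple $Z=(\nabla\varrho,J,\div\Pi)$
satisfies
\[
\D Z=\mathsf AZ-\begin{pmatrix}\nabla\div J\\0\\ \div\div\Theta\end{pmatrix}
+O_{n-2}(\eta E),\qquad
\mathsf A=\begin{pmatrix}1&6&0\\0&-2&-1\\ \frac65&\frac{18}5&-1\end{pmatrix}.
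\]
\end{lemma}

\prf
Let $\psi$ be one of $q^0$, $q_i$, $q_iq_k/q^0$, and let
$M_\psi=\sigma^{-1}\int\psi\phi\,dq$. By \eqref{ssvlasov},
\begin{align*}
\D M_\psi+\frac1\sigma\div\!\int\psi\,\hat q\,\phi\,dq
={}&\frac1\sigma\int\mathrm{div}_q(\psi V)\,\phi\,dq\\
&-\frac{\sigma'}\sigma M_\psi
+\frac1\sigma\int\big(\partial_s\psi\,\phi-\psi X\cdot\nabla\phi\big)\,dq .
\end{align*}
We have $|\partial_s\psi|\leq C\alpha$, so the gradient of the second line is
$O_{n-2}(\eta E)$. For $\psi=q_i$ the second line itself is $O_{n-1}(\eta E)$,
since then $\partial_s\psi=0$ and $M_\psi=J_i=O_n(E)$.

In the first integral on the right,
\[
\mathrm{div}_q(\psi V)=\sum_{i,k}\partial_ic_k\,\partial_{q_i}(q_k\psi)
-\nabla N\cdot\nabla_q(q^0\psi).
\]
Replacing $\phi(s,x,q)$ by the isotropic function $\phi(s,0,q)$ causes an error
$O_n(E^2)$. The functions $\partial_{q_i}(q_k\psi)$ and $\nabla_q(q^0\psi)$ are
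homogeneous of degree one in $(\alpha,q)$ and Lipschitz. Replacing $\alpha$ by
zero in them causes an error $O_n(\alpha E)$. Also,
$\sigma^{-1}\int|q|\phi(s,0,q)\,dq=1+O(\alpha)$. It remains to average over the
directions of $q$. Since $\nabla c$ is symmetric, we find that up to
$O_n(\eta E)$ the integral equals
\[
\tfrac43\div c,\qquad-\tfrac43\partial_iN,\qquad
\tfrac4{15}\big(\delta_{ik}\div c+2\partial_ic_k\big)
\]
in the three cases. Now we take the gradient of the first equation and the
divergence of the third one. We use $\nabla\D=(\D+1)\nabla$ and
$\Delta c=\nabla\div c$. Up to $O_{n-2}(\eta E)$ this gives
\begin{align*}
(\D+1)\nabla\varrho&=\tfrac43\nabla\div c-\nabla\div J,\\
\D J&=-\tfrac43\nabla N-\div\Pi,\\
(\D+1)\div\Pi&=\tfrac45\nabla\div c-\div\div\Theta .
\end{align*}
Inserting \eqref{linfields} completes the proof.
\prfe

The characteristic polynomial of $\mathsf A$ is
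\[
z^3+2z^2+\tfrac{13}5z+\tfrac85=(z+1)\big(z^2+z+\tfrac85\big),
\]
with the roots $-1$ and $-\frac12\pm i\sqrt{27/20}$. The complex pair
corresponds to the growing modes mentioned in the introduction, shifted by $-1$
because $Z$ carries one spatial derivative. We fix a scalar product on $\R^3$
with $\langle\mathsf A\xi,\xi\rangle\leq-\frac12\langle\xi,\xi\rangle$, use it
for the three entries of $Z$, and let $Z_k=\|\nabla^kZ\|$. The backward
characteristics of $\D$ remain in the ball. Hence Lemma~\ref{lem:moments} and
\eqref{moments} imply that
\begin{equation}\label{Zk}
Z_k'\leq-\big(k+\tfrac12\big)Z_k+KE_{k+2,0}+C\eta E,\quad0\leq k\leq n-2 .
\end{equation}
Moreover, $Z_k\leq CE$ for these $k$.

\subsection{Conclusion of the proof}

By \eqref{dk} and \eqref{moments}, up to terms $CE^2$,
\begin{gather*}
d_n\leq K(E_{n,0}+E_{n-1,0}),\qquad d_{n-1}\leq K(E_{n-1,0}+Z_{n-2}),\\
d_k\leq K(Z_k+Z_{k-1}),\quad1\leq k\leq n-2 .
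\end{gather*}
Let $z_1=E_{n,0}+E_{n-1,0}+Z_{n-2}$. Then \eqref{Ek} and \eqref{Zk} yield
\[
z_1'\leq-(n-2-K)z_1+C\eta E .
\]
Since $K$ does not depend on $n$, we can now fix $n\geq K+3$. We continue the
list $z_1,z_2,\ldots$ with
\[
Z_{n-3},\ E_{n-2,0},\ Z_{n-4},\ E_{n-3,0},\ \ldots,\ Z_0,\ E_{1,0},
\]
followed by the $E_{k,l}$ with $k,l\geq1$ in the order of increasing $l$. In
this list $Z_{k-1}$ comes after $E_{k+1,0}$, and $E_{k,0}$ comes after $Z_k$
and $Z_{k-1}$. Therefore \eqref{Ek}, \eqref{Ekl}, and \eqref{Zk} show that
\[
z_i'\leq-\tfrac12z_i+C\sum_{i'<i}z_{i'}+C\eta E\quad\mbox{for all }i.
\]
For a sufficiently small $\vartheta>0$ the sum
$\mathcal E=\sum\vartheta^iz_i$, which is comparable to $E$, satisfies
$\mathcal E'\leq-\frac13\mathcal E+C\eta\,\mathcal E$. Since $\eta$ is
integrable,
\begin{equation}\label{decay}
E(s)\leq C\delta_0e^{-s/3}.
\end{equation}
By Lemma~\ref{lem:transport} and \eqref{small} we also have
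$E_{0,l}\leq\Lambda_l+C\delta_0^{1/2}$, $\sigma\geq\sigma_0-C\delta_0^{1/2}$,
and $|\lambda-1|\leq C\delta_0$. For small $\delta_0$ this improves all of
\eqref{boot}. Since $|V|\leq Cq^0$, the support of $\phi$ remains bounded on
bounded intervals. Lemma~\ref{lem:cont} now shows that the solution exists and
satisfies \eqref{boot} for all $s\geq0$.

By \eqref{Hprime}, $H$ is increasing and comparable to $e^{2s}$. Hence
$t_*=t_0+\int_0^\infty ds/H<\infty$, and $\frac d{dt}H^{-1}=-H'/H\to-2$. On the
spheres $Hr=3/2$ we have $hr=\frac32\lambda>1$. This proves (a). Part (b)
follows from the equation $dx/ds=x+\xi+O(\eta)$ for causal curves. Finally,
$|\partial_s\phi(s,0,q)|\leq E$ and $|\phi(s,x,q)-\phi(s,0,q)|\leq2E$, so (c)
follows from \eqref{decay} and \eqref{small}.
\prfe

\section{Proof of Theorem~\ref{thm:bh}}

\subsection{Preliminaries}

Let $L$ denote the squared angular momentum of a particle. It is conserved, and
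hence bounded on the support of $f$. The trace $S=-g^{ab}T_{ab}$ and the
tangential pressure $p_T$ are given by
\[
S=\int\Big(1+\frac L{r^2}\Big)f\,\frac{dp}{p^0},\qquad
2p_T=\int\frac L{r^2}f\,\frac{dp}{p^0}\leq S .
\]
By the angular Einstein equation the quotient has the Gauss curvature
$\kappa=2m/r^3-4\pi S-8\pi p_T$, and
$\partial_u\partial_v\ln\Omega^2=\frac12\Omega^2\kappa$. Together with
\eqref{hess} this gives
\begin{align}
\partial_u\partial_v\,r^2&=-\tfrac12\Omega^2+2\pi r^2\Omega^2S,\label{wr}\\
\partial_u\partial_v\ln(\Omega^2r)&=\frac{\Omega^2}{4r^2}
-\pi\Omega^2(S+4p_T).\label{wO}
\end{align}
The mass does not appear in these two equations. Next,
\begin{equation}\label{kretsch}
R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}
=4\kappa^2+\frac8{r^2}\nabla_a\nabla_br\,\nabla^a\nabla^br+\frac{16m^2}{r^6}
\geq\frac{16m^2}{r^6},
\end{equation}
because $\nabla_u\nabla_ur$ and $\nabla_v\nabla_vr$ are both non-positive.

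Where $\partial_vr\geq0$ we have $\partial_um\leq0\leq\partial_vm$, and
elsewhere $2m>r$. Consider a curve in $\Q$ along which $u$ is non-increasing
and $v$ is non-decreasing. It follows that along this curve
\begin{equation}\label{mono}
m\geq\min\{\,m\mbox{ at the starting point},\ \tfrac12\inf r\,\}.
\end{equation}

We use the extension theorem of \cite{DR16}: if a closed null rectangle without
its future vertex lies in $\Q$ away from the center, has finite volume, and
$r$ is bounded above and below on it by positive constants, then the vertex
belongs to $\Q$. In our situation the volume is automatically finite, since
\eqref{ray} implies $\Omega^2\leq C|\partial_ur|$ on the rectangle.

The following lemma is a version of an argument of Burnett \cite{Bu}.

\begin{lemma}\label{lem:life}
If $m/r^3\geq\mu>0$ on a causally convex, spherically symmetric subset of
$\M$, then every causal curve in this set has length at most $\pi/\sqrt\mu$.
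\end{lemma}

\prf
By global hyperbolicity there is a longest causal geodesic between the orbits
through the two endpoints of a given curve, and it lies in the set. If its
length $\ell$ is positive, it is orthogonal to the orbits and hence radial.
A unit vector $\xi$ normal to its radial plane is parallel along it. By
\eqref{hess} the tidal term in the direction $\xi$ equals
$-\ddot r/r=m/r^3+4\pi T(e,e)\geq\mu$, where $e$ is the radial unit normal of
the geodesic. By continuity this bound also holds at the center. The second
variation in the direction $\sin(\pi\tau/\ell)\,\xi$ gives
$\mu\leq\pi^2/\ell^2$.
\prfe

\subsection{Proof of part (a)}

By \eqref{ray}, $r$ is eventually monotone along each outgoing ray. Suppose
that $r\geq r_0>0$ near the future end of the ray $u=u_2$. We first claim that
this ray extends to $v=1$. If it ends at $v_1<1$, let $u_3\leq u_2$ be the
smallest number with $(u_3,v_1)\notin\Q$ and $u_3\geq-v_1$. A small rectangle
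with future vertex $(u_3,v_1)$ lies in $\Q$, except for this vertex, and on it
$r$ is bounded above and below because $\partial_ur<0$. This contradicts the
extension theorem.

For $u<u_H$ the radius is unbounded on the outgoing ray, so $\partial_vr>0$ by
\eqref{ray}. Hence $\partial_vr\geq0$ on the event horizon, and by the claim the
horizon extends to $v=1$.

It remains to exclude a ray $u=u_2>u_H$ which extends to $v=1$ with $r\geq r_0$
for $v$ near $1$. The rays between $u_H$ and $u_2$ then have the same property.
A trapped sphere lies in $\{u>u_H\}$, so we may assume that $u_2$ is smaller
than its coordinate $u$. By \eqref{mono} we can then choose $v_0<1$ with
$v_0>|u_H|,|u_2|$ such that $m(u_2,v_0)>0$ and $r(u_2,v)\geq r_0$ for
$v\geq v_0$.

Let $R=2M+1$. For $u<u_H$ close to $u_H$ we have $r(u,v_0)<R$. Let $v(u)>v_0$
be the value with $r(u,v(u))=R$, and define
\[
\mathcal R=[u,u_2]\times[v_0,v(u)],\qquad
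\mathcal S=[u,u_H]\times[v_0,v(u)].
\]
The constants below do not depend on $u$. On $\mathcal R$ we have
$r_0\leq r\leq R$, and $m\geq\min\{m(u_2,v_0),r_0/2\}$ by \eqref{mono}.

For a rectangle $\mathcal A\subset\mathcal R$ let $\tau(\mathcal A)$ be the
supremum of the lengths of causal curves over $\mathcal A$. By Liouville's
theorem the spacetime integral of $S$ over $\mathcal A$ is the integral, over
all particles, of $\int(1+L/r^2)\,d\tau$ taken along the part of the world line
over $\mathcal A$. The total number of particles is finite, and the volume
element is $2\pi r^2\Omega^2du\,dv$. Therefore
\begin{equation}\label{matter}
\iint_{\mathcal A}\Omega^2S\,du\,dv\leq C\,\tau(\mathcal A).
\end{equation}
The use of particle conservation to control this integral is due to
\cite{DR16}. By Lemma~\ref{lem:life}, $\tau(\mathcal R)\leq C$. If we integrate
\eqref{wr} over $\mathcal R$, the left hand side is at most $2R^2$ in modulus,
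and so
\[
\iint_{\mathcal R}\Omega^2\,du\,dv\leq C .
\]
The right hand side of \eqref{wO} is thus bounded in $L^1(\mathcal R)$.
Integrating this equation over $[u',u_2]\times[v_0,v]$ shows that
\[
C^{-1}\Omega^2(u_2,v)\leq\Omega^2(u',v)\leq C\,\Omega^2(u_2,v),\quad
(u',v)\in\mathcal R .
\]
The last two estimates imply that $\int_{v_0}^{v(u)}\Omega^2(u_2,v)\,dv\leq C$.
The length of a causal curve is at most $\int\Omega\sqrt{du\,dv}$, so by the
Cauchy-Schwarz inequality
\[
\iint_{\mathcal S}\Omega^2\,du\,dv\leq C(u_H-u),\qquad
\tau(\mathcal S)\leq C\sqrt{u_H-u}.
\]
Now we integrate \eqref{wr} over $\mathcal S$ and use \eqref{matter}. Since
$r\leq2M$ on the horizon,
\begin{align*}
R^2-4M^2&\leq r^2(u,v(u))-r^2(u_H,v(u))\\
&\leq r^2(u,v_0)-r^2(u_H,v_0)+C\sqrt{u_H-u}.
\end{align*}
The right hand side tends to zero as $u\to u_H$, which is a contradiction.
\prfe

\subsection{Proof of part (b)}

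Let $\gamma$ be a future inextendible causal curve in $\{u>u_H\}$. Its
coordinates increase to a limit $(u_\infty,v_\infty)$, which does not belong to
$\Q$ by strong causality. If $u_\infty=v_*$, then $r\to0$ and
$m/r^3\to\infty$ along $\gamma$ by \eqref{covered}, and Lemma~\ref{lem:life}
applies to $\{u\geq u'\}$ for $u'$ near $v_*$.

Let $u_\infty<v_*$. The ray $u=u_\infty$ ends at some $v_1\leq v_\infty$. Given
$r'>0$, part (a) provides $v'<v_1$ such that $r<r'$ and $\partial_vr<0$ at
$(u_\infty,v')$. By continuity and \eqref{ray}, both inequalities hold on
$\Q\cap\{u'\leq u\leq u_\infty,\ v\geq v'\}$ for some $u'<u_\infty$. This set is
causally convex and contains a final segment of $\gamma$, and on it
$2m/r^3>r^{-2}$. Again $r\to0$, $m/r^3\to\infty$, and the length of $\gamma$ is
finite. In view of \eqref{kretsch} this proves Theorem~\ref{thm:main}~(b).

To prove inextendibility we reduce to radial light rays, as in \cite{DR16}.
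Suppose that there is a future $C^2$ extension. By
\cite[Proposition~2.2 and Remark~2.5]{Sb} it has a chart in which $\partial_0$
is timelike and which contains an achronal Lipschitz graph
$\{x^0=F(x^1,x^2,x^3)\}$ with the following properties: the graph consists of
future boundary points of $\M$, and the region below it belongs to $\M$ and
lies to the future of the initial slice. Let $z$ be a point of the graph at
which $F$ is differentiable. Let $\gamma$ be a short unit speed timelike
geodesic which ends at $z$. By achronality it lies below the graph.

The curvature is bounded along $\gamma$, so $\gamma$ remains in $\{u<u_H\}$.
Since the horizon extends to $v=1$, it follows that $v\to1$ along $\gamma$. In
particular, eventually $v>v_*$ and $r\geq r(u_H,v)\geq r_0>0$.

Let $U$ be the normalized radial part of $\dot\gamma$, let $e$ be the outward
radial unit vector orthogonal to it, and let $\ell_\pm=U\pm e$. Then
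\[
g(\ell_\pm,\dot\gamma)=-\sqrt{1+L/r^2},\qquad g(\ell_+,\ell_-)=-2 .
\]
Hence the null vectors $\ell_\pm$ are bounded in the chart. Along a sequence of
points of $\gamma$ they converge to future directed null vectors at $z$ whose
sum is timelike. By achronality the differential of $x^0-F$ at $z$ is
non-negative, and hence positive, on the open cone of future timelike vectors.
So it is positive on at least one of the two limits. The null geodesic from $z$
in this direction immediately passes above the graph. By continuous dependence,
the corresponding radial null geodesic from a point of $\gamma$ close to $z$
reaches the graph within a compact part of the chart. As a geodesic in $\M$ it
is future inextendible and incomplete, and the curvature is bounded along it.

This is impossible. If the geodesic is outgoing, then $u<u_H$, so $r$ is an
unbounded concave function of the affine parameter and the geodesic is
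complete. If it is ingoing, then it misses the center because $v>v_*$. It
therefore crosses the horizon, and the curvature blows up along it.
\prfe

\end{document}
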